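# Variational Approach to Relativistic Bubbles: Exact Wall Equations and Nonlinear Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The action principle of relativistic hydrodynamics is applied, without an ansatz for the density, to a bubble of one stiff fluid immersed in another. The wall carries a surface tension $\sigma$. For spherical motion we obtain an exact relativistic Rayleigh-Plesset equation which includes the emission of sound. We then prove that the static bubble of radius $R_0$ is nonlinearly asymptotically stable against small nonspherical, irrotational perturbations with a center of symmetry, provided that $3(\varepsilon+P)R_0>2\sigma$ in its interior. The solution exists for all time and relaxes at any prescribed power rate. It is the limit of the motions generated by a sequence of effective Lagrangians.

## I. INTRODUCTION

Since the work of Rayleigh and Plesset [1], the pulsation of a bubble in a liquid has been described by an ordinary differential equation for its radius. Keller and collaborators added the loss of energy to sound by letting the velocity potential obey a linear wave equation [2]. Relativistic versions of this problem arise when droplets of one phase of dense matter form inside another.

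Elze, Hama, Kodama, Makler and Rafelski [3] obtained a relativistic Rayleigh-Plesset equation by inserting a homogeneous density profile into the hydrodynamic action. It was later extended to finite temperature, with the surface tension left for future work [4]. This equation applies to any equation of state, but it is an uncontrolled approximation. The whole liquid responds instantaneously to the wall, the bubble is spherical by assumption, and the single degree of freedom conserves its energy. It cannot tell whether a disturbed bubble comes back to rest.

For an inviscid compressible liquid this question is difficult even in Newtonian theory. Shapiro and Weinstein [5] proved radiative decay of nonspherical oscillations in the linear approximation, and stated nonlinear stability as an expectation. Further linear results are given in Refs. [6,7]. Zou [8] treated the nonlinear problem in spherical symmetry, for a homogeneous gas and for exponentially long times. He remarked that a Chaplygin liquid would allow global solutions.

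For relativistic liquids with a free surface, local existence is known [9], and static configurations have been studied under spherical perturbations [10]. The recent global solutions of Disconzi, Hu and Luo [11] are spherically symmetric and rely on expansion into vacuum. We know of no earlier global stability theorem, outside spherical symmetry, for a static relativistic fluid with a free surface.

Here we prove such a theorem for stiff matter, whose sound speed equals that of light. This is the hard phase of Christodoulou [12]. The model is Lorentz invariant and causal, both fluids are dynamical, and there is no viscosity. Only the radiation of sound damps the motion.

Several ingredients are familiar. The pressure form of the action goes back to Schutz [13], and surface terms have been added to it for superfluids [14]. Our spherical reduction follows the idea of Refs. [2,15]. The stability threshold is the known one for compressible capillary drops [16]. We combine a high-order energy bound with low-order decay as in Ref. [17], and we obtain decay from resolvent bounds as in Ref. [18].

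The main new step is a polynomial resolvent bound for the two fluids coupled through a massive wall. It holds although every sound ray inside the bubble is trapped. We also arrange the nonlinear problem so that its effective Lagrangians obey uniform estimates.

Section II sets up the action, and Sec. III gives the exact spherical equations. In Sec. IV we state the stability theorem and construct the effective Lagrangians. Section V contains the two basic estimates, and Sec. VI completes the proof. Section VII discusses the scope of the result.

## II. VARIATIONAL APPROACH

We set $c=1$ and use the signature $(+,-,-,-)$. The labels $-$ and $+$ refer to the inside and the outside of the bubble. Each phase has its own constants $B$ and $\kappa>0$ in the equation of state

$$\varepsilon=B+\tfrac12\kappa n^2,\qquad P=\varepsilon-2B .$$

The action density of Ref. [3] is $-\varepsilon(n)-nu^\mu\partial_\mu\xi$, with $u^\mu u_\mu=1$. Stationarity in $n$ and $u^\mu$ gives $\partial_\mu\xi=-(d\varepsilon/dn)u_\mu$, and the action density then equals $P$. In terms of $\phi=-\xi/\sqrt\kappa$,

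$$\partial_\mu\phi=hu_\mu,\qquad h=\sqrt{\varepsilon+P},\qquad P=\tfrac12\partial_\mu\phi\,\partial^\mu\phi-B. \tag{1}$$

Let $\Sigma$ be the world tube of the wall, $|\Sigma|$ its volume, and $D_\pm$ the regions which it separates. We take

$$I=\int_{D_-}P_-\,d^4x+\int_{D_+}P_+\,d^4x-\sigma|\Sigma|,\qquad\sigma>0. \tag{2}$$

Varying $\phi_\pm$ and displacing $\Sigma$, we find

$$\Box\phi_\pm=0\ \text{ in }D_\pm,\qquad \nu^\mu\partial_\mu\phi_\pm=0,\quad \sigma\mathcal K=P_--P_+\ \text{ on }\Sigma. \tag{3}$$

Here $\nu^\mu$ is the outward unit normal and $\mathcal K$ is the trace of the extrinsic curvature. As long as $\partial^\mu\phi_\pm$ are timelike and future directed, these are the relativistic Euler equations for two irrotational fluids with an impermeable wall. The conserved particle number in the bubble is proportional to

$$\mathcal N=\int_{\rm bubble}\partial_t\phi_-\,d^3x .$$

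The static bubble has radius $R_0$, potentials $\phi_\pm=\alpha_\pm t$ with $\alpha_\pm>0$, and $P_--P_+=2\sigma/R_0$.

## III. SPHERICALLY SYMMETRIC CASE

### A. Exact wall equations

Let $R$ be the radius of the wall and $\theta$ its rapidity. In this section a prime denotes the derivative in proper time $\tau$, so that $t'=\cosh\theta$ and $R'=\sinh\theta$. The last of Eqs. (3) reads

$$\sigma\Big(\theta'+\frac{2\cosh\theta}{R}\Big)=P_--P_+,\qquad P_\pm=\tfrac12h_\pm^2-B_\pm . \tag{4}$$

In either phase $r\phi=f(t+r)+g(t-r)$. On the wall, $\partial_t\phi=h\cosh\theta$, $\partial_r\phi=-h\sinh\theta$ and $\phi'=h$. Applying $\partial_t\pm\partial_r$ to $r\phi$ gives

$$2f^{(1)}(t+R)=\phi+Rhe^{-\theta},\qquad -2g^{(1)}(t-R)=\phi-Rhe^{\theta},$$

where superscripts count derivatives with respect to the argument. Since $(t\pm R)'=e^{\pm\theta}$, one more differentiation eliminates $\phi$:

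$$\begin{aligned}2f^{(2)}(t+R)&=\mathcal I[h]\equiv he^{-2\theta}\big[e^{\theta}+\sinh\theta-R(\theta-\ln h)'\big],\\ -2g^{(2)}(t-R)&=\mathcal O[h]\equiv he^{2\theta}\big[e^{-\theta}-\sinh\theta-R(\theta+\ln h)'\big].\end{aligned}$$

Regularity at the center requires $g=-f$ inside the bubble. Hence

$$\mathcal O[h_-](\tau)=\mathcal I[h_-](\tau_*),\qquad\text{where }(t+R)(\tau_*)=(t-R)(\tau). \tag{5}$$

### B. Relativistic Rayleigh-Plesset equation

If no sound arrives from outside, $2f^{(2)}$ keeps its static value $\alpha_+$ in the liquid. Therefore

$$R\,\frac{d}{d\tau}\big(\theta-\ln h_+\big)=e^\theta+\sinh\theta-\frac{\alpha_+}{h_+}\,e^{2\theta}. \tag{6}$$

Equations (4)–(6) are exact for any amplitude and any wall speed below that of light. If the gas pressure is instead prescribed as a function of $R$, Eqs. (4) and (6) form a closed system of ordinary differential equations.

For the slow limit, put $\Pi=(P_+-P_\infty)/\alpha_+^2$, so that $h_+=\alpha_+\sqrt{1+2\Pi}$. Count $\Pi$ as of order $\dot R^2$ and $R\,d/dt$ as of order $\dot R$. Multiplying Eq. (6) by $1-\dot R$ and expanding to third order, we get

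$$(1-\dot R)R\ddot R+\tfrac32\big(1-\tfrac13\dot R\big)\dot R^2=(1+\dot R)\Pi+R\dot\Pi .$$

This is the Keller-Miksis equation [2]. Its third-order terms describe radiation, and they are absent from the time-reversible equation of Ref. [3].

## IV. NONSPHERICAL MOTION

### A. Stability theorem

We choose units with $R_0=\sigma=1$ and write $a_\pm=\alpha_\pm^2$. The wall is $r=\rho(t,\hat x)$ with $\hat x\in S^2$, and $\phi_\pm=\alpha_\pm t-\psi_\pm$.

Fix $R_1\ge2$. We call the values of $\rho-1,\ \rho_t,\ \psi_\pm,\ \partial_t\psi_\pm$ at $t=0$ *admissible* if they have the following properties.

1. They are smooth up to the wall and compatible. That is, the time derivatives computed from the wave equations and the wall equation satisfy $\nu^\mu\partial_\mu\phi_\pm=0$ to all orders.
2. They vanish for $r>R_1$.
3. $\mathcal N$ has its static value $\mathcal N_0$.
4. They are invariant under a group $\Gamma\subset O(3)$ that fixes no nonzero vector.

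The third condition selects the equilibrium. The fourth prevents the bubble from drifting; the simplest case is symmetry under $\vec x\to-\vec x$.

**Theorem.** *Assume $3a_->2$, which in ordinary units means $3(\varepsilon+P)_-R_0>2\sigma$. Fix integers $p\ge1$ and $j\ge2$. There are constants $N_0$, $\delta_0>0$ and $C$ with the following property.*

*For admissible data of $C^{N_0}$ norm $\delta\le\delta_0$, Eqs. (3) have a classical solution for all $t\ge0$. It satisfies $|\partial\psi_\pm|\le C\delta$ everywhere, and*

$$\|\rho(t)-1\|_{C^j(S^2)}+\sum_\pm\|\partial\psi_\pm(t)\|_{C^j(r\le R_1)}\le C\delta\,(1+t)^{-p}. \tag{7}$$

*It is unique among classical solutions near the static bubble. On bounded time intervals it is the limit, in the energy norm, of the motions given by the effective Lagrangians defined below.*

### B. Effective Lagrangians

We first fix the domain. Take a smooth function $\chi$ supported in $(\frac12,\frac32)$ with $\chi(1)=1$, and set

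$$r=s+\chi(s)(\rho-1),\qquad w_\pm(t,s,\hat x)=\psi_\pm(t,r\hat x),\qquad \eta=\tfrac13(\rho^3-1).$$

The wall now lies at $s=1$, and the unknown is $U=(w_-,w_+,\eta)$. Variations are denoted by $V=(v_-,v_+,\zeta)$. Volume integrals use the flat metric in $(s,\hat x)$ and run over both phases. We write $\Omega=(\Omega_1,\Omega_2,\Omega_3)$ for the rotation generators, and

$$[w]=\alpha_+w_+|_{s=1}-\alpha_-w_-|_{s=1}.$$

The pressure differs from its static value by $-\alpha\psi_t+\frac12(\psi_t^2-|\nabla\psi|^2)$. Up to a total time derivative, the linear term contributes exactly $-\int[w]\eta_t\,d\hat x$ to the Lagrangian. The static pressure difference contributes $2\int\eta\,d\hat x$. Thus Eq. (2) gives

$$L=L_2(U)+\int_{S^2}F(q(U))\,d\hat x,$$

$$L_2=\tfrac12\int(w_t^2-|\nabla w|^2)\,d^3x+\int_{S^2}\Big\{\tfrac12\eta_t^2-\tfrac12|\Omega\eta|^2+\eta^2-[w]\eta_t\Big\}d\hat x .$$

Here $F$ consists of the terms of third and higher order in

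$$1+2\eta-\rho\sqrt{\rho^2(1-\rho_t^2)+|\Omega\rho|^2}+\frac12\int_{1/2}^{3/2}\Big\{\Big(w_t-\frac{r_tw_s}{r_s}\Big)^2-\frac{w_s^2}{r_s^2}-\frac1{r^2}\Big|\Omega w-\frac{w_s\Omega r}{r_s}\Big|^2\Big\}r^2r_s\,ds .$$

Its argument collects the local quantities

$$q(U)=\big(\eta,\ \eta_t,\ \Omega\eta;\ \ w_t,\ w_s,\ s^{-1}\Omega w\ \text{ on }0<s<2R_1;\ \ w_+\text{ on }1<s<2R_1\big).$$

For each $(t,\hat x)$ we regard $q$ as a vector in a Hilbert space $\mathcal H$, in which functions of $s$ carry the $L^2(s^2ds)$ norm.

The function $F$ is at most quadratic in the function-valued components, with coefficients that depend smoothly on $\eta,\eta_t,\Omega\eta$. It is therefore smooth, with bounded derivatives, on a small ball of $\mathcal H$. It is also rotation invariant, and $F=O(|q|^3)$. Because of this structure, the estimates will need no radial derivatives of $q$.

We allow an external force $G(t,\hat x)\in\mathcal H$ by setting

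$$L_G=L+\int G\cdot q(U)\,d\hat x .$$

Let $X_M$ be the following finite-dimensional space of trial functions:

- $w_-$ is a polynomial in $s\hat x$ of degree at most $M$.
- $w_+$ is a combination of $c_i(s)Y_{\ell m}(\hat x)$ with $i,\ell\le M$. The fixed functions $c_i\in C_c^\infty[1,\infty)$ have dense span in $H^1(s^2ds)$.
- $\eta$ is a combination of $Y_{\ell m}$ with $\ell\le M$.

These spaces are $O(3)$ invariant, and their union is dense in $H^1$. The $M$-th effective Lagrangian is the restriction of $L_G$ to $X_M$. Its mass matrix is positive definite while $q$ is uniformly small, so it defines ordinary differential equations.

### C. Energy identity

Define the energy norm by

$$\|U\|_E^2=\int(w_t^2+|\nabla w|^2)\,d^3x+\int(\eta_t^2+|\Omega\eta|^2+\eta^2)\,d\hat x .$$

Norms without a subscript are $L^2$ norms. Hardy's inequality gives $\|q(U)\|\le C\|U\|_E$. The energy belonging to $L_2$ is

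$$E_2(U)=\tfrac12\|U\|_E^2-\tfrac32\|\eta\|^2,$$

because the coupling term is linear in the velocity.

Consider a Lagrangian

$$\mathcal L=L_2(W)+\int\Big\{\tfrac12\mathsf A[q(W),q(W)]+Q\cdot q(W)\Big\}d\hat x \tag{8}$$

with a given symmetric form $\mathsf A(t,\hat x)$ and a given vector $Q(t,\hat x)$. Its Hamiltonian $H$ obeys $dH/dt=-\partial\mathcal L/\partial t$, so that

$$\begin{aligned}|H-E_2(W)|&\le C\big(\|\mathsf A\|_\infty\|W\|_E^2+\|Q\|\,\|W\|_E\big),\\ |dH/dt|&\le C\big(\|\mathsf A_t\|_\infty\|W\|_E^2+\|Q_t\|\,\|W\|_E\big).\end{aligned} \tag{9}$$

This holds on $X_M$. It also holds for the full equations whenever $W_t$ is an allowed variation.

The difference of two small solutions of $L_G$ solves Eq. (8) with $Q=0$ and with $\mathsf A$ the average of $F''$ along the segment joining them. Equation (9), the bound $\frac{d}{dt}\|\eta\|\le\|\eta_t\|$ and Gronwall's inequality then prove uniqueness.

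Let $Z$ stand for $\partial_t$ or $\Omega_i$, and $Z^I$ for a product of $|I|$ such operators. On $\mathcal H$-valued functions, $\Omega_i$ also rotates the vector components, so that $Zq(U)=q(ZU)$. We put

$$|q|_k(t)=\sum_{|I|\le k}\|Z^Iq(t)\|_{L^2(S^2;\mathcal H)} .$$

Sobolev's inequality on the sphere bounds $\sup_{\hat x}|Z^Iq|$ by $C|q|_{|I|+2}$.

### D. Preparation of the initial state

Fix a large even integer $N$. We show that admissible data can be produced from rest by a smooth, $\Gamma$-invariant force with

$$G=0\ \text{ outside }-1\le t\le0,\qquad |G|_{N+1}\le C\delta. \tag{10}$$

By Borel's lemma there is a smooth, $\Gamma$-invariant function $U^0$ on $t\le0$ whose Taylor series at $t=0$ is the one dictated by the data and the equations. We may take it to vanish near $t\le-1$ and for $s>R_1$. For $N_0$ large, its $C^{N+4}$ norm can be made at most $C\delta$, since the tail of the Borel series can be made arbitrarily small in that norm.

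The first variation of $\int L\,dt$ at $U^0$ has the form $\int\mathfrak r(t)[V(t)]\,dt$. By compatibility, the functional $\mathfrak r(t)$ vanishes to infinite order at $t=0$. Its value on $V=(1,0,0)$ is $d\mathcal N/dt$.

Split off from $V$ the mean $\bar v$ of $v_-$ over the ball. On the remainder, the components of $q(V)$ without time derivatives control the $H^1$ norm in $s<2R_1$. The Riesz theorem therefore represents this part of $\mathfrak r$ as a pairing with $q(V)$, and the representation commutes with $Z$ and $\Gamma$.

The mean contributes $-\int(\mathcal N-\mathcal N_0)\bar v_t\,dt$, which is again a pairing with $q(V)$. By the third admissibility condition, $\mathcal N-\mathcal N_0$ vanishes to infinite order at $t=0$.

Let $G$ be the negative of the sum of these two representatives, extended by zero to $t>0$. Then Eq. (10) holds and $U^0$ solves the equations of $L_G$ for $t\le0$. By uniqueness, it suffices to solve these equations with $U=0$ for $t\le-1$. We denote by $U_M$ the corresponding motion in $X_M$.

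## V. ENERGY AND RADIATION DAMPING

### A. A bound uniform in the number of parameters

Put $k=N/2+2$, and define

$$\mathcal E(t)=\sum_{|I|\le N}\|Z^IU\|_E,\qquad A(t)=|q(U)|_k,\qquad\mathcal A(t)=\int_{-1}^tA\,dt' .$$

Note that $A\le C\mathcal E$.

**Lemma 1.** *There are $\delta_1>0$ and $C_1$, independent of $M$ and $T$, such that the following holds. If $U_M$ satisfies $\mathcal E,\mathcal A\le\delta_1$ on $[-1,T]$, then $\mathcal E\le C_1(\delta+\mathcal A(T))$ there.*

*Proof.* Both $L_2$ and $X_M$ are invariant under rotations and time translations. Hence $W=Z^IU_M$ solves the equations of the Lagrangian (8) on $X_M$, with

$$\mathsf A=F''(q),\qquad Q=Q_I+Z^IG,\qquad Q_I=Z^IF'(q)-F''(q)Z^Iq .$$

Expand $Q_I$, $\partial_tQ_I$ and $Z^IF'(q)$ by the chain rule for $|I|\le N$, using $F''(q)=O(|q|)$. Every term is bounded by a product of at least two factors $|Z^Jq|$. Each factor has $|J|\le N$, and all but one have $|J|\le N/2$. We estimate the highest factor in $L^2$ and the others in $L^\infty$. This gives

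$$\|Q_I\|+\|\partial_tQ_I\|+|F'(q)|_N\le CA\mathcal E,\qquad\|\mathsf A\|_\infty+\|\mathsf A_t\|_\infty\le CA. \tag{11}$$

Let $\mathcal E_*$ be the maximum of $\mathcal E$ on $[-1,T]$. All derivatives of $U_M$ vanish at $t=-1$, so Eqs. (9)–(11) yield

$$|E_2(Z^IU_M)|\le C\big(\mathcal E_*^3+\mathcal A(T)\mathcal E_*^2+\delta\mathcal E_*\big).$$

It remains to control the negative term in $E_2$. If $Z^I=ZZ^J$, then $\|Z^I\eta\|\le\|Z^JU_M\|_E$. For empty $I$ we use $\|\eta\|\le\int\|\eta_t\|\,dt\le\mathcal A(T)$. Induction on $|I|$ now gives

$$\mathcal E_*^2\le C\big(\mathcal E_*^3+\mathcal A(T)\mathcal E_*^2+\delta\mathcal E_*+\mathcal A(T)^2\big).$$

For small $\delta_1$ the first two terms on the right are absorbed, and the lemma follows. ∎

### B. Decay of the linear motion

We write $\langle t\rangle=(1+t^2)^{1/2}$. In this subsection $G$ is an arbitrary force.

**Lemma 2.** *Let $3a_->2$. For each $p$ there is an integer $m$ such that the following holds for every $k$. Suppose that $U$ solves the equations of $L_2+\int G\cdot q\,d\hat x$ up to time $T$, that $U$ and $G$ vanish for $t\le-1$, and that $U$ has no $\ell=1$ component. Then*

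$$\big\|\langle t\rangle^p|q(U)|_k\big\|_{L^2(-1,T)}\le C\big\|\langle t\rangle^p|G|_{k+m}\big\|_{L^2(-1,T)}, \tag{12}$$

*with $C$ independent of $T$.*

The proof takes the rest of this section. We fix a real spherical harmonic of degree $\ell\ne1$ and a time dependence $e^{-i\omega t}$, and set

$$\lambda^2=\ell(\ell+1),\qquad\mu=1+\ell+|\omega| .$$

A quantity is *polynomially bounded* if it is at most $C\mu^b$, with $C$ and $b$ independent of $\ell$ and $\omega$.

For $s>2R_1$ the retarded solution is a multiple of the spherical Hankel function $h_\ell^{(1)}(\omega s)$. Define

$$\Lambda(\omega)=-\omega\,\frac{d}{d\omega}\ln h^{(1)}_\ell(\omega).$$

The equations for the radial profiles are $\mathcal B_\omega(U,V)=g(V)$ for all $V$, where

$$\begin{aligned}\mathcal B_\omega(U,V)={}&\int_0^{2R_1}\Big\{w_sv_s+\Big(\frac{\lambda^2}{s^2}-\omega^2\Big)wv\Big\}s^2ds+2R_1\Lambda(2R_1\omega)\,(wv)|_{s=2R_1}\\&+(\lambda^2-2-\omega^2)\eta\zeta-i\omega\eta[v]+i\omega[w]\zeta\end{aligned}$$

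and $g(V)=\int\hat G\cdot q_{-\omega}(V)\,d\hat x$. Here $q_\omega$ means $q$ with $\partial_t$ replaced by $-i\omega$. We regard $\mathcal B_\omega$ as an operator from $H^1$ on $s<2R_1$ to its dual. It is a compact perturbation of the $H^1$ scalar product, so it is Fredholm of index zero.

Our aim is to bound the map $\mathcal R(\omega):\hat G\mapsto q_\omega(U)$.

#### 1. The outgoing wave

For $\omega>0$ let $y=\omega|h^{(1)}_\ell(\omega)|$. It is classical [19] that

$$y^2=\sum_{i=0}^\ell s_i\,\omega^{-2i},\qquad s_0=1,\quad s_i>0 .$$

Thus $y\ge1$, and $y$ is nonincreasing and logarithmically convex. The function $\beta=-y'/y$ satisfies $0\le\omega\beta\le\ell$ and $\beta'\le0$. The Bessel equation and its Wronskian give

$$y''=\Big(\frac{\lambda^2}{\omega^2}-1\Big)y+y^{-3},\qquad\Lambda=1+\omega\beta-\frac{i\omega}{y^2}. \tag{13}$$

In particular $1\le|\Lambda|\le\mu$. Since $\beta'=\beta^2-y''/y\le0$, we also have

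$$\beta^2\le\frac{\lambda^2}{\omega^2}-1+y^{-4}. \tag{14}$$

We need three consequences. Let $d=\lambda-\omega$, and let $K\ge2$ be a constant to be fixed below.

*(a) If $d\ge K\lambda^{1/3}$, then $|\Lambda|\ge\frac12\omega\sqrt{d/\lambda}$.*

On $[\omega,\omega+d/2]$, Eq. (13) gives $y''/y\ge d/\lambda$. Hence $-\beta'\ge d/\lambda-\beta^2$ there, and $\beta\ge0$ at the right end. Comparison with the Riccati equation yields

$$\beta(\omega)\ge\sqrt{d/\lambda}\,\tanh\big(\tfrac12d^{3/2}\lambda^{-1/2}\big)\ge\tfrac12\sqrt{d/\lambda}.$$

*(b) If $d<K\lambda^{1/3}$ and $\lambda\ge(2K)^{3/2}$, then $y\le C_K\lambda^{1/6}$.*

Here $\omega\ge\lambda/2$. At frequencies above $\omega_1=\lambda+\lambda^{1/3}$, Eq. (14) gives $y^{-4}\ge\frac12\lambda^{-2/3}$, which proves the claim there. On $[\omega,\omega_1]$, Eq. (14) gives $\beta\le C_K\lambda^{-1/3}$ wherever $y\ge\lambda^{1/6}$. This interval has length at most $(K+1)\lambda^{1/3}$, so $\ln y$ exceeds $\ln(2\lambda^{1/6})$ by at most a constant.

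*(c) For ${\rm Im}\,\omega\ge-\frac12$, $\Lambda$ is analytic, and $\Lambda$ and $\Lambda'$ are polynomially bounded.*

Let $\omega_1,\dots,\omega_\ell$ now denote the zeros of $h_\ell^{(1)}$, which lie in the lower half plane. Then

$$\Lambda=\ell+1-i\omega-\sum_i\frac{\omega}{\omega-\omega_i}.$$

Comparing the imaginary part with Eq. (13), we find

$$\sum_i\frac{|{\rm Im}\,\omega_i|}{|\omega-\omega_i|^2}\le1$$

on the real axis. The choice $\omega={\rm Re}\,\omega_i$ shows that ${\rm Im}\,\omega_i\le-1$, and the claim follows.

#### 2. Reduction to the wall

Let $\omega>0$; negative frequencies follow by complex conjugation. The parts $g_\pm$ of $g$ that act on $v_\pm$ are compactly supported elements of $H^{-1}(\mathbb R^3)$. Let $w^0_\pm$ be their convolutions with $e^{i\omega|x|}/4\pi|x|$.

Schur's test for this kernel and its gradient bounds the local $L^2$ norm of $w_\pm^0$ by $C\mu\|g\|$. The interior elliptic estimate then bounds the local $H^1$ norm by $C\mu^2\|g\|$.

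The differences $z_\pm=w_\pm-w^0_\pm$ solve the homogeneous radial equation. Therefore

$$z_+=b_+\frac{h^{(1)}_\ell(\omega s)}{h^{(1)}_\ell(\omega)},\qquad z_-=b_-J(s),\qquad J(s)=\omega^{-\ell}j_\ell(\omega s).$$

With $J_0=J(1)$ and $J_1=J'(1)$, the remaining equations are

$$\begin{gathered}-\Lambda b_++i\omega\alpha_+\eta=c_+,\qquad J_1b_-+i\omega\alpha_-\eta=c_-,\\(\lambda^2-2-\omega^2)\eta+i\omega(\alpha_+b_+-\alpha_-J_0b_-)=c_0 .\end{gathered}$$

The numbers $c_\pm,c_0$ are polynomially bounded multiples of $\|g\|$. To see this, test with $v_-=s^\ell$, with a fixed cutoff function $v_+$, and with $\zeta=1$.

Eliminating $b_+$ and writing $c=c_0+i\omega\alpha_+c_+/\Lambda$, we obtain

$$\eta=\frac{J_1c+i\omega\alpha_-J_0c_-}{\Delta},\qquad b_-=\frac{Dc_--i\omega\alpha_-c}{\Delta}, \tag{15}$$

where

$$D=\lambda^2-2-\omega^2-\frac{a_+\omega^2}{\Lambda},\qquad\Delta=DJ_1-a_-\omega^2J_0 .$$

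We shall prove that

$$\frac{|J_0|+|J_1|}{|\Delta|}\quad\text{is polynomially bounded}, \tag{16}$$

except for $\ell=0$ near $\omega=0$.

This suffices to bound $\mathcal B_\omega^{-1}$ polynomially. Indeed, Eqs. (15) and (16) control $\eta$, $b_+$, $z_-(1)$ and $z_-'(1)$. Outside the bubble, the monotonicity of $y$ gives $|z_+|\le|b_+|$ and $|z_+'|\le C\mu|b_+|$. Inside, the radial equation gives

$$\begin{aligned}2\omega^2\int_0^1J^2s^2ds&=J_1^2+J_0J_1+(\omega^2-\lambda^2)J_0^2,\\ \int_0^1\big\{s^2J'^2+(\lambda^2-\omega^2s^2)J^2\big\}ds&=J_0J_1 .\end{aligned} \tag{17}$$

Together with Poincaré's inequality, these identities control $z_-$ in $H^1$.

#### 3. The determinant

*Slow ripples: $d\ge K\lambda^{1/3}$.* Put $\varkappa^2=\lambda^2-\omega^2$, so that $\varkappa^2\ge\lambda d\ge K$. We have

$$J_0^2=\int_0^1(sJ^2)'ds\le\frac2\varkappa\int_0^1(s^2J'^2+\varkappa^2J^2)\,ds\le\frac2\varkappa J_0J_1,$$

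by the second of Eqs. (17). That identity also shows $J_0J_1>0$. Hence $0<J_0/J_1\le2/\varkappa$. Using (a), we find

$$\Big|\frac{\Delta}{J_1}\Big|\ge\lambda d-2-2(a_++a_-)\lambda^{3/2}d^{-1/2}\ge\lambda d\big\{1-2(a_++a_-)K^{-3/2}\big\}-2 .$$

We fix $K$ so large that the right side is at least one. This proves Eq. (16) in the present range.

*Radiating modes.* Since $J_0$ and $J_1$ are real, ${\rm Im}\,\Delta=J_1\,{\rm Im}\,D$. Therefore

$$|J_1|\le\frac{|\Delta|}{|{\rm Im}\,D|},\qquad a_-\omega^2|J_0|\le|\Delta|+|D||J_1|,\qquad|{\rm Im}\,D|=\frac{a_+\omega^3}{y^2|\Lambda|^2}.$$

So Eq. (16) holds wherever $\omega$ is bounded away from zero and $y$ is polynomially bounded. This covers the range of (b). By the monotonicity of $y$, it also covers the finitely many $\ell$ with $\lambda<(2K)^{3/2}$ when $\omega$ exceeds any fixed positive number.

*Low frequencies.* For these finitely many $\ell$, if $\ell\ge2$, then $\Delta(0)=(\lambda^2-2)J_1(0)\ne0$. Continuity gives Eq. (16) near $\omega=0$.

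For $\ell=0$ we have $J_0\to1$ and $J_1\simeq-\omega^2/3$, so that

$$\Delta=\omega^2\big(\tfrac23-a_-+o(1)\big).$$

The force acts on a constant $v_-$ only through its time derivative. Testing with $v_-=1$ therefore gives $c_-=O(\omega)\|\hat G\|$. By Eq. (15), $\eta$, $b_+$ and $\omega b_-$ are all $O(\|\hat G\|)$. Since $q$ contains $w_-$ only through its derivatives, $\mathcal R(\omega)$ is bounded as $\omega\to0$ along the real axis.

#### 4. Complex frequencies

Let $\gamma={\rm Im}\,\omega>0$, and extend $w_+$ to infinity by the decaying Hankel function. Take $V=i\bar\omega\bar U$ and the real part of the equation. The coupling terms cancel, leaving

$$\gamma\big\{\|\nabla w\|^2+|\omega|^2\|w\|^2+(\lambda^2-2+|\omega|^2)|\eta|^2\big\}\le|\omega|\,\|\hat G\|\,\|q_\omega(U)\| .$$

For $\ell\ge2$ the braces control $\|q_\omega(U)\|^2$. For $\ell=0$, testing with $v_-=1$ gives

$$\alpha_-|\eta|\le3^{-1/2}|\omega|\,\|w_-\|+C\|\hat G\| .$$

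Because $3a_->2$, this absorbs the term $-2|\eta|^2$, up to $C\|\hat G\|^2$. In both cases $\mathcal B_\omega$ is injective, hence invertible, and

$$\|\mathcal R(\omega)\|\le C(1+|\omega|/\gamma). \tag{18}$$

By (c), $\mathcal B_\omega$ is analytic in a fixed strip about the real axis, with a polynomially bounded derivative. A Neumann series thus extends the bound on $\mathcal B_\omega^{-1}$ to discs of radius $C^{-1}\mu^{-b}$ about real frequencies.

Near the exceptional point $\ell=\omega=0$, the analytic Fredholm theorem shows that $\mathcal R$ is meromorphic. It is bounded along the real axis, so it has no pole there.

Combining these discs with Eq. (18), we see that $\mathcal R$ is analytic and polynomially bounded in the closed upper half plane. By Cauchy's estimate on the discs, each derivative $\partial_\omega^i\mathcal R$ is polynomially bounded on the real axis.

To finish, extend $G$ past $T$ by a finite-order reflection and a cutoff in $[T,T+1]$. This increases the right side of Eq. (12) by at most a fixed factor. By Eq. (9), it does not change the solution before $T$. By density we may assume that $G$ is smooth.

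For each harmonic, the contour of the inverse Laplace transform can now be moved to the real axis, where $\widehat{q(U)}=\mathcal R\hat G$. The weight $t^p$ corresponds to $p$ derivatives in $\omega$, and powers of $\mu$ correspond to the operators $Z$. Plancherel's theorem and summation over the harmonics give Eq. (12). ∎

## VI. GLOBAL SOLUTION

We return to the force (10). We take $N$ so large that $k+m\le N$, where $k=N/2+2$ and $m$ is given by Lemma 2.

### A. Decay of a small nonlinear solution

Suppose that $U$ is a $\Gamma$-invariant solution of the full equations on $[-1,T]$, starting from rest, with $\mathcal E\le\delta_2$. It has no $\ell=1$ component, since such a component would define a vector fixed by $\Gamma$.

Apply Lemma 2 with the force $G+F'(q)$. By Eq. (11),

$$\|\langle t\rangle^pA\|_{L^2(-1,T)}\le C\delta+C\delta_2\|\langle t\rangle^pA\|_{L^2(-1,T)} .$$

We fix $\delta_2\le\delta_1$ small enough to absorb the last term. Since $p\ge1$, the Schwarz inequality then gives

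$$\|\langle t\rangle^pA\|_{L^2(-1,T)}\le C\delta,\qquad\mathcal A(T)\le C_2\delta, \tag{19}$$

with constants independent of $T$.

### B. Convergence of the effective Lagrangians

Suppose that a sequence $U_M$, with $M\to\infty$, satisfies $\mathcal E\le\delta_2$ on $[-1,T]$. We claim that a subsequence converges to a solution $U$ of the full equations with the same bound, and that $\mathcal A_M(T)\to\mathcal A(T)$.

Choose a subsequence for which all $Z^IU_M$ with $|I|\le N$ converge weak-$*$ in the energy norm. The bound on $\mathcal E$ passes to the limit. By Sobolev embedding and the Arzelà–Ascoli theorem, we may also assume $\eta_M\to\eta$ in $C^2([-1,T]\times S^2)$.

For given $\eta$, the equations obtained by varying $w$ are linear in $w$. Their coefficients converge uniformly, together with one time derivative. The weak limit $w$ therefore satisfies these equations.

The wall equation is quadratic in $w$, so for it we need strong convergence. Let $\Pi_M$ be the $H^1$-orthogonal projection on the trial functions for $w$. The difference $w_M-\Pi_Mw$ vanishes for $t\le-1$. It solves the projected linear equations with coefficients given by $\eta_M$, and with a source linear in $\partial v$ and $v|_{s=1}$.

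The coefficients of this source are of three kinds:

- the projection error $\partial(\Pi_Mw-w)$, multiplied by bounded coefficients;
- $\partial w$, multiplied by the difference of the coefficients at $\eta_M$ and $\eta$;
- the boundary term $\partial_t(\eta_M-\eta)$.

Each tends to zero in $L^2$ of space and time, together with its time derivative. For the first kind this follows from dominated convergence, since $w,w_t,w_{tt}$ are bounded in $H^1$.

We apply the identity $dH/dt=-\partial\mathcal L/\partial t$ to this linear problem, and control the boundary term by the trace inequality. Gronwall's inequality gives

$$\sup_t\|U_M-U\|_E\to0 .$$

Consequently $F'(q(U_M))\to F'(q(U))$ in $L^2$, and $U$ satisfies the wall equation as well.

Finally, $q(U_M)$ converges in $L^2$ and is bounded in $H^N$ on $[-1,T]\times S^2$. By interpolation it converges in $H^k$, so $\mathcal A_M(T)\to\mathcal A(T)$. Each $U_M$ is $\Gamma$-invariant by uniqueness for ordinary differential equations, and hence so is $U$.

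### C. Continuation to all times

We may assume $\delta>0$. Choose $\delta_0$ so that $2C_2\delta_0$ and $C_1(1+2C_2)\delta_0$ are both smaller than $\delta_2$. Let $T_M\le\infty$ be the first time at which $\mathcal A_M=2C_2\delta$. By Lemma 1 and continuity, $U_M$ exists up to $T_M$ and satisfies

$$\mathcal E_M\le C_1(1+2C_2)\delta<\delta_2 . \tag{20}$$

In particular $A_M\le C\delta$, so $T_M+1$ has a positive lower bound.

Suppose that $T_M\to T<\infty$ along a subsequence, and take $T'<T$. By Sec. VI B, a further subsequence converges on $[-1,T']$ to a solution, which obeys Eq. (19). Hence

$$2C_2\delta=\lim\mathcal A_M(T_M)\le C_2\delta+C\delta\,(T-T').$$

This is false for $T'$ close to $T$. Therefore $T_M\to\infty$.

A diagonal subsequence now gives a global solution satisfying Eqs. (19) and (20). By uniqueness, the whole sequence converges on bounded intervals, and the limit equals $U^0$ for $t\le0$. For $t\ge0$ the force vanishes, so the limit solves the original initial value problem.

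It remains to pass to pointwise bounds. Equation (19) and Sobolev's inequality in time give

$$|q|_{k-1}\le C\delta\langle t\rangle^{-p}.$$

Near the wall, the equation for $w$ is the wave equation in the coordinates $(t,s,\hat x)$, and the coefficient of $w_{ss}$ is bounded away from zero. It expresses $w_{ss}$ through terms with at most one radial derivative. Differentiating it repeatedly, we recover all radial derivatives from those counted in $|q|_{k-1}$. Away from the wall, the interior elliptic estimate for $\nabla^2w=w_{tt}$ does the same.

For $N$ large compared with $j$, Sobolev embedding then gives Eq. (7). The same elliptic estimate on unit balls, combined with Eq. (20), gives $|\partial\psi_\pm|\le C\delta$ everywhere. Thus $\partial^\mu\phi_\pm$ stay timelike, and we have a classical flow of the two fluids. This proves the theorem. ∎

## VII. DISCUSSION AND CONCLUDING REMARKS

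For stiff matter, we have replaced the homologous approximation of Ref. [3] by exact equations, and have shown that a nonspherical bubble returns to rest under the full nonlinear dynamics. The proof also justifies the effective Lagrangian method for this problem, since its approximations converge as the number of parameters grows.

The threshold in the theorem cannot be lowered. For $\ell=0$ and $\omega=i\gamma$,

$$\frac{\Delta}{J_1}=\gamma^2-2+\frac{a_+\gamma^2}{1+\gamma}+\frac{a_-\gamma^2}{\gamma\coth\gamma-1}.$$

This tends to $3a_--2$ as $\gamma\to0$ and to $+\infty$ as $\gamma\to\infty$. If $3a_-<2$, the linearized problem therefore has a growing mode.

The damping is not uniformly exponential, even in the linear theory. For $\ell=0$ the resonances solve $\omega\cot\omega-1=a_-\omega^2/D$, which at high frequency becomes

$$\cot\omega=\frac{1-a_-}{\omega}+\frac{ia_+a_-}{\omega^2}+O(\omega^{-3}).$$

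The roots have ${\rm Im}\,\omega\simeq-a_+a_-/({\rm Re}\,\omega)^2$. A massive wall is almost opaque to short waves, and some loss of derivatives in Eq. (12) is unavoidable.

The symmetry of the data was used only to remove the dipole mode. If the bubble is held in a trap, which adds $-\frac12k_0|\int\eta\,\hat x\,d\hat x|^2$ to $L_2$ with any $k_0>0$, the number $\lambda^2-2$ for $\ell=1$ is replaced by a positive constant. The low-frequency argument and Eq. (18) then apply to $\ell=1$, while $E_2$ only gains a nonnegative term. For a trapped bubble the theorem thus holds with no symmetry at all.

A free bubble with general data can acquire a drift velocity, and we have not proved stability of the moving bubble. Vorticity, gravity and softer equations of state also lie outside the present result. For a softer fluid the bulk equation is itself nonlinear, so shock formation would have to be addressed.
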